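\documentclass[11pt, leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\wt}{\widetilde}
\newcommand{\bF}{\mathbf F}
\newcommand{\bE}{\mathbf E}
\newcommand{\bL}{\mathbf L}
\newcommand{\bK}{\mathbf K}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\SO}{{\rm SO}}
\newcommand{\TO}{{\rm TO}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Gsc}{G_{\rm sc}}
\DeclareMathOperator{\tr}{tr}

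\title{Base change for Bernstein centers \\ beyond the principal series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a quasi-split group over a non-archimedean local field $F$, and let $E/F$ be cyclic. Haines conjectured that base change of orbital integrals commutes with the stable Bernstein center. We prove this in all Bernstein blocks for $p$-adic symplectic, unitary and special orthogonal groups (up to the outer automorphism in the even orthogonal case). In positive characteristic we prove it for every $G$, for the central elements given by traces of Langlands parameters. For arbitrary $G$ and $F$ we prove the base change fundamental lemma for the centers of all principal series blocks, with no condition on depth, residue characteristic or ramification.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-archimedean local field, of any characteristic. Let $E/F$ be a cyclic extension of degree $r$, possibly ramified, whose Galois group is generated by $\theta$. Let $G$ be a quasi-split connected reductive $F$-group. For $\phi\in C_c^\infty(G(E))$ and a strongly regular semisimple $\gamma\in G(F)$, put
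$$
\SO^\theta_\gamma(\phi)=\sum_\delta \TO_{\delta\theta}(\phi),
$$
the sum of the twisted orbital integrals over the $\theta$-conjugacy classes in $G(E)$ with norm $\gamma$. This is zero if $\gamma$ is not a norm. We call $\phi$ and $f\in C_c^\infty(G(F))$ {\em associated} if $\SO^\theta_\gamma(\phi)=\SO_\gamma(f)$ for all such $\gamma$. In characteristic zero this implies the usual identities at all semisimple elements (\cite[Prop.~7.2]{Cl90}; see steps (1), (3), (6) in \cite[\S7.3]{H12}).

For unramified $G$ and $E/F$, Clozel \cite{Cl90} and Labesse \cite{Lab90} showed that a spherical function is associated to its image under the base change homomorphism. Haines extended this to centers of parahoric Hecke algebras \cite{H09}, and then to centers of depth-zero principal series blocks \cite{H12}. Recently Li \cite{Li} removed the condition on the depth, when $p$ does not divide the order of the absolute Weyl group. All this is over $p$-adic fields. The analogues of \cite{H09} and \cite{H12} in positive characteristic are due to Bartling--Ito \cite{BI} and Jiang \cite{Ji}.

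These theorems are evidence for a conjecture of Haines \cite[Conj.~6.2.3]{H14}, which concerns all blocks and all test functions: if $\phi,f$ are associated and $z$ lies in the stable Bernstein center of $G(E)$, then $z*\phi$ and $b(z)*f$ are associated, where $b$ comes from restricting Langlands parameters from $W_F$ to $W_E$. It is known for ${\rm GL}_n$ by work of Scholze \cite[Thm.~C]{Sch}; see \cite{CH} for related results on inner forms. For $r=1$ it is a stability statement, studied by Varma \cite{Var} and proved for the Fargues--Scholze center of a $p$-adic group by Hansen \cite{Han}. Base change liftings for Fargues--Scholze parameters have also been constructed by modular methods \cite{CF}, but these liftings are not defined through orbital integrals.

Our first goal is to prove the conjecture in the following two settings. In each, an irreducible smooth representation $\pi$ has a semisimple parameter $\lambda_\pi$, and we specify an equivalence relation $\approx$ on the semisimple parameters of $W_E$.

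\smallskip

(a) {\em $F$ has characteristic $p>0$ and $G$ is arbitrary.} Here $\lambda_\pi$ is the parameter of Genestier--Lafforgue \cite{GL}, or equivalently \cite{LH} that of Fargues--Scholze \cite{FS}, transported by a fixed isomorphism $\overline{\mathbb Q}_\ell\cong\C$. We write $\lambda\approx\lambda'$ if $\lambda(w)$ and $\lambda'(w)$ are $\widehat G$-conjugate for each $w\in W_E$.

\smallskip

(b) {\em $F$ is $p$-adic and $G$ is symplectic, special orthogonal or unitary.} Here $\lambda_\pi(w)=\varphi_\pi(w,{\rm diag}(|w|^{1/2},|w|^{-1/2}))$, where $\varphi_\pi$ is the parameter of Arthur \cite{Ar} or Mok \cite{Mok}. The relation $\approx$ is conjugacy under $\widehat G$, or under ${\rm O}_{2n}(\C)$ if $G$ is even orthogonal.

\smallskip

Write $\fZ(G(F))$ for the Bernstein center, and $z(\pi)$ for the scalar by which an element $z$ acts on $\pi$.

\begin{thm}\label{main}
Assume {\rm (a)} or {\rm (b)}. Let $z\in\fZ(G(E))$ and $z'\in\fZ(G(F))$. Suppose there is a function $\beta$ on the set of $\approx$-classes such that
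$$
z(\Pi)=\beta(\lambda_\Pi),\qquad z'(\pi)=\beta(\lambda_\pi|_{W_E})
$$
for all irreducible representations $\Pi$ of $G(E)$ and $\pi$ of $G(F)$. If $\phi$ and $f$ are associated, then so are $z*\phi$ and $z'*f$.
\end{thm}

Every element of the stable Bernstein center which is constant on $\approx$-classes gives such a pair, with $z'=b(z)$. Thus the conjecture holds in full for $p$-adic symplectic, odd orthogonal and unitary groups, also for ramified $E/F$. In case (a) the theorem applies to all the functions $\lambda\mapsto\tr V(\lambda(w))$, where $V$ is an algebraic representation of ${}^LG_E$. It applies equally to the elements $Z_V$ of the test function conjecture \cite{H14}, which are averages of these over a coset of inertia. Combining it with Kottwitz's theorem on unit elements (Theorem \ref{unit}) gives a fundamental lemma at arbitrarily deep level. We write $e_K$ for the idempotent attached to a compact open subgroup $K$.

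\begin{coro}\label{levels}
In Theorem \ref{main}, let $E/F$ be unramified, and let $\mathcal G$ be a smooth affine $\cO_F$-model of $G$ with connected special fiber. Then $z*e_{\mathcal G(\cO_E)}$ and $z'*e_{\mathcal G(\cO_F)}$ are associated.
\end{coro}

This covers parahoric subgroups, their pro-unipotent radicals and their congruence subgroups.

Our second goal is to settle the principal series case for all $F$, $E$ and $G$. Fix an $F$-rational Borel subgroup $B=T_0U$, with normalized Jacquet functor $r_B$. Let $T_0(F)_c$ be the maximal compact subgroup of $T_0(F)$, and $\chi$ a smooth character of it. To avoid any reliance on the construction of types, we call $e\in C_c^\infty(G(F))$ a {\em $\chi$-unit} if
$$
\tr\pi(e)=\dim\,(r_B\pi)^\chi\quad\text{for all irreducible }\pi .
$$
Likewise, for a $\theta$-invariant smooth character $\wt\chi$ of $T_0(E)_c$, a {\em twisted $\wt\chi$-unit} is a function $\wt e\in C_c^\infty(G(E))$ with $\tr(\Pi(\wt e)I_\theta)=\tr(I_\theta\,|\,(r_B\Pi)^{\wt\chi})$ for every $\theta$-stable irreducible $\Pi$ with intertwiner $I_\theta$. Such functions always exist, and Lemma \ref{units} gives a formula for them. For $z\in\fZ(G(E))$ and a character $\xi$ of $T_0(E)$, let $z(\xi)$ be the scalar by which $z$ acts on the normalized principal series of $\xi$. Let $N:T_0(E)\to T_0(F)$ be the norm. Define $b(z)\in\fZ(G(F))$ by $b(z)(\xi)=z(\xi\circ N)$ on the principal series blocks, and by zero on the others.

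\begin{thm}\label{ps}
Let $F$, $E$ and $G$ be arbitrary. Let $\wt e$ be a twisted $\wt\chi$-unit, and for each of the finitely many $\chi$ with $\chi\circ N=\wt\chi$ let $e_\chi$ be a $\chi$-unit. Then for every $z\in\fZ(G(E))$ the functions
$$
z*\wt e\qquad\text{and}\qquad\sum_{\chi\circ N=\wt\chi} b(z)*e_\chi
$$
are associated.
\end{thm}

The types $(J,\rho)$ used in \cite{H12}, \cite{Li} and \cite{Ji} are $\theta$-stable over $E$, and the Jacquet map $\pi^\rho\to(r_B\pi)^\chi$ is bijective for them. Hence their idempotents $e_\rho$ are (twisted) units in our sense. The center of $\cH(G,\rho)$ consists of the functions $z*e_\rho$. If $G$ and $E/F$ are unramified, then $\chi$ is determined by $\chi\circ N$ \cite[Lemma 8.2.1]{H12}. So Theorem \ref{ps} contains the main theorems of \cite{H12} and \cite{Li}, and that of \cite{Ji} at strongly regular elements.

Let us be clear about what is not proved. For $p$-adic groups outside (b) we obtain only Theorem \ref{ps}. In case (a) the relation $\approx$ can be coarser than conjugacy, and then we reach only a subalgebra of the stable center. Case (b), and nothing else here, uses the endoscopic classification \cite{Ar,Mok}. The last ingredients of that classification are supplied by the preprints \cite{AGIKMS,HD}.

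Both theorems follow from one spectral criterion for association, Theorem \ref{density}. It is a form of the {\em local data} of Clozel \cite{Cl90} and Hales \cite{Hal}, which are also the tool of \cite{H12,Li,Ji}. The comparison behind it is a simple case of the stabilization of Kottwitz and Labesse \cite{Ko86a,Lab99}, carried out over function fields in \cite{Ji}. Our version holds for every quasi-split group. It detects all strongly regular classes, including those which are not elliptic or are not norms, and it retains the Hecke eigenvalues at the other places. We therefore need no descent formulas and no reductions on $G$. In particular we avoid the reduction to adjoint groups in \cite{H12}, which was found to be flawed and was repaired in \cite{Li,Ji}. Theorem \ref{main} follows because the Hecke eigenvalues determine the local parameters; this use of global parameters is familiar, see for instance \cite[\S9]{Har}. Theorem \ref{ps} follows by Labesse's method of elementary functions \cite{Lab90}.

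The article is arranged as follows. Section \ref{not_sec} fixes notation, and section \ref{loc_sec} collects local facts about associated functions. Section \ref{TF_sec} compares two simple trace formulas, and section \ref{data_sec} extracts the local data from them. Theorem \ref{main} is proved in section \ref{main_sec}, and Theorem \ref{ps} in section \ref{ps_sec}.

\section{Further notation}\label{not_sec}

Let $k$ be a local or global field with separable closure $k^s$. Let $k'$ be a cyclic \'etale $k$-algebra of degree $r$, with generator $\theta$. For a $k$-group $H$ put $\wt H={\rm Res}_{k'/k}H$. Over $k^s$ this is $H^r$, with $\theta(x_1,\dots,x_r)=(x_2,\dots,x_r,x_1)$ and with $H$ embedded diagonally. Put $Nx=x\,\theta(x)\cdots\theta^{r-1}(x)$. For a torus $Y$ the kernel $Y^1$ of $N:\wt Y\to Y$ is a torus, and $1-\theta$ identifies $\wt Y/Y$ with $Y^1$.

Let $G$ be quasi-split over $k$. Let $c:G\to\fc={\rm Spec}\,k[G]^G$ be the adjoint quotient. Let $\wt c:\wt G\to\fc$ send $\delta$ to the common image under $c$ of the components of $N\delta$. A strongly regular $\gamma\in G(k)$ is a {\em norm} of $\delta\in\wt G(k)$ if $c(\gamma)=\wt c(\delta)$. Equivalently, $N\delta=g^{-1}\gamma g$ with $g\in\wt G(k^s)$. Conjugation by $g$ then identifies the $\theta$-centralizer of $\delta$ with the centralizer $T$ of $\gamma$, over $k$. We use the same measure on both in forming
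$$
\TO_{\delta\theta}(\phi)=\int_{T(k)\backslash\wt G(k)}\phi(x^{-1}\delta\theta(x))\,d\bar x .
$$
Every strongly regular point of $\fc(k)$ lifts to $G(k)$ (\cite[\S4]{Ko82}; for imperfect $k$ see \cite[Appendix A]{HK}). Statements about $\wt G$ include statements about $G$, as the case $r=1$.

For each $\theta$-stable irreducible representation $\Pi$ of $G(E)$ we fix $I_\theta\ne0$ with $I_\theta\Pi(g)=\Pi(\theta g)I_\theta$. It also acts on $r_B\Pi$. We write $\Gsc$ for the simply connected cover of the derived group, and we suppress the map $\Gsc\to G$ from the notation.

\section{Associated functions}\label{loc_sec}

\subsection{A criterion in terms of measures}

Let $k$ be local. Fix Haar measures on $G(k)$ and $\wt G(k)$, and use them to regard functions as measures.

\begin{lemma}\label{push}
The functions $\phi$ and $f$ are associated if and only if $\wt c_*\phi=c_*f$ as measures on $\fc(k)$.
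\end{lemma}

\begin{proof}
Let $\gamma$ be strongly regular with centralizer $T$. Since $c|_T$ is \'etale at $\gamma$, we may use $T$ as a chart on $\fc$. Let $\omega_G,\omega_T$ be invariant volume forms, and put $\Delta(\gamma)=\det(1-{\rm Ad}\,\gamma\,|\,\mathfrak g/\mathfrak t)$. By Weyl's Jacobian computation, $c$ is smooth along the fiber $T\backslash G$ through $\gamma$. Moreover, the form induced on this fiber by $\omega_G$ and by the form $\omega_T$ on the base is $\pm\Delta(\gamma)$ times the quotient form $\omega_G/\omega_T$.

The same holds for $\wt G$ and $\wt c$. Indeed, the assertion is unchanged by rescaling the forms, so we may check it over $k^s$. In the coordinates $(\delta_1,\dots,\delta_{r-1};\delta_1\cdots\delta_r)$ on $G^r$, the element $x^{-1}\delta\theta(x)$ is
$$
(x_1^{-1}\delta_1x_2,\ \dots,\ x_{r-1}^{-1}\delta_{r-1}x_r;\ x_1^{-1}\delta_1\cdots\delta_rx_1).
$$
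For fixed $x_1$ and $\delta$, the first $r-1$ entries are a volume-preserving function of $(x_2,\dots,x_r)$. This reduces us to the untwisted case.

Hence the two measures have the densities $|\Delta(\gamma)|\,\SO^\theta_\gamma(\phi)$ and $|\Delta(\gamma)|\,\SO_\gamma(f)$. These are integrals along the fibers of a submersion. They are therefore continuous, and locally constant if $k$ is non-archimedean. The elements not lying over strongly regular points have measure zero, so the lemma follows.
\end{proof}

The proof also shows that the strongly regular norms form an open set. Suppose $k'=k^r$. Then every element is a norm, and $\phi$ is associated to its push-forward under the multiplication $G(k)^r\to G(k)$; every $f$ arises in this way. Similarly, multiplication reduces the case of any $k'$ to the case of a field.

\begin{theorem}[Kottwitz \cite{Ko86b}]\label{unit}
Let $k$ be non-archimedean and $k'/k$ unramified. Let $\mathcal G$ be a smooth affine $\cO_k$-model of $G$ with connected special fiber. Then $e_{\mathcal G(\cO_{k'})}$ and $e_{\mathcal G(\cO_k)}$ are associated.
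\end{theorem}

Kottwitz works over $p$-adic fields. At strongly regular elements his argument uses only Lang's theorem for $\mathcal G$, and it is valid in every characteristic. Compare also \cite[Thm.~6.2]{BI}.

\subsection{Twisted classes with a given norm}

Let $k$ be local or global, and let $\gamma\in G(k)$ be strongly regular with centralizer $T$. Consider pairs $(a,t)$, where $a=(a_\sigma)$ is a Galois $1$-cocycle in $\wt T(k^s)$, and $t\in\wt T(k^s)$ satisfies
$$
Nt=\gamma,\qquad\sigma(t)=a_\sigma^{-1}\,t\,\theta(a_\sigma).
$$
Let $\cP_\gamma(k)$ be the set of these pairs modulo $(a_\sigma,t)\sim(sa_\sigma\sigma(s)^{-1},\,st\theta(s)^{-1})$, for $s\in\wt T(k^s)$.

\begin{lemma}\label{classes}
{\rm (i)} The $\theta$-conjugacy classes in $\wt G(k)$ with norm $\gamma$ correspond bijectively to the elements of $\cP_\gamma(k)$ for which $a$ becomes trivial in $H^1(k,\wt G)$.

{\rm (ii)} There is a class $o(\gamma)\in H^2(k,T)$, compatible with localization, which vanishes if and only if $\cP_\gamma(k)\neq\emptyset$. In that case $H^1(k,T)$ acts simply transitively on $\cP_\gamma(k)$.
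\end{lemma}

\begin{proof}
(i) Given $\delta$ with $N\delta=g^{-1}\gamma g$, put $a_\sigma=g\sigma(g)^{-1}$ and $t=g\delta\theta(g)^{-1}$. Then $Nt=\gamma$. The elements $a_\sigma$ centralize $\gamma$, and so does $t$, because $\theta(Nt)=t^{-1}(Nt)t$. Thus $(a,t)$ is a pair as above. Changing $g$ gives an equivalent pair. Conversely, if $a_\sigma=g\sigma(g)^{-1}$, then $g^{-1}t\theta(g)$ is rational with norm $\gamma$, and $g$ is unique up to right multiplication by $\wt G(k)$.

(ii) Fix $t_0$ with $Nt_0=\gamma$. Every pair is equivalent to some $(a,t_0)$. Here $a$ can be any cocycle lifting the cocycle $t_0\sigma(t_0)^{-1}$ along $1-\theta:\wt T\to T^1$. Two lifts give equivalent pairs exactly when they differ by a coboundary in $T$. Take $o(\gamma)$ to be the obstruction to lifting.
\end{proof}

\subsection{Two kinds of auxiliary functions}

Now let $k$ be non-archimedean.

\begin{lemma}\label{bump}
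Let $\gamma_0$ be a strongly regular norm with centralizer $T$, and let $\Omega$ be a sufficiently small compact open neighborhood of $\gamma_0$ in $T(k)$. Then the number of $\theta$-conjugacy classes with norm $\gamma$ is the same for all $\gamma\in\Omega$. Moreover, there is $\phi_\Omega\in C_c^\infty(\wt G(k))$, supported on the elements having a norm in $\Omega$, whose twisted orbital integral at each such element is $1$.
\end{lemma}

\begin{proof}
As $N:\wt T\to T$ is smooth, there is an analytic map $s:\Omega\to\wt T(k)$ with $Ns(\gamma)=\gamma\gamma_0^{-1}$. Then $(a,t)\mapsto(a,s(\gamma)t)$ is a bijection $\cP_{\gamma_0}(k)\to\cP_\gamma(k)$. Let $g_i^{-1}t_i\theta(g_i)$ represent the finitely many classes with norm $\gamma_0$. By Lemma \ref{classes}, the elements $\delta_i(\gamma)=g_i^{-1}s(\gamma)t_i\theta(g_i)$ represent those with norm $\gamma$. Their $\theta$-centralizers $T_i$ do not depend on $\gamma$. If $c$ is injective on $\Omega$, the map $(x,\gamma)\mapsto x^{-1}\delta_i(\gamma)\theta(x)$ is an \'etale bijection from $\coprod_i(T_i(k)\backslash\wt G(k))\times\Omega$ onto $\wt c^{\,-1}(c(\Omega))$. On each piece, let $\phi_\Omega$ be a function of $x$ alone with integral $1$.
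\end{proof}

We write $f_\Omega$ for the corresponding function on $G(k)$. Note that $\phi_\Omega$ is associated to a positive multiple of $f_\Omega$.

A function $f$ is {\em cuspidal} if $\int f(xny)\,dn=0$ for all $x,y$, whenever the integral is over the unipotent radical of a proper parabolic subgroup.

\begin{lemma}\label{cusp}
Let $G$ be split, and let the residue field $\mathbb F_q$ of $k$ be sufficiently large in terms of the root datum. Then there are a cuspidal idempotent $f$ supported on $G(\cO_k)$, and a strongly regular $\gamma\in G(\cO_k)$, with $\SO_\gamma(f)\ne0$.
\end{lemma}

\begin{proof}
Let $S$ be an elliptic maximal torus of $G_{\mathbb F_q}$, with rational Weyl group $W_S$. As $q\to\infty$, the proportion of elements of $S(\mathbb F_q)$ which are not strongly regular tends to $0$. So does the proportion of characters $\eta$ with non-trivial stabilizer in $W_S$. Fix a strongly regular $s$. The Deligne--Lusztig character value $R_S^\eta(s)=\sum_{w\in W_S}\eta(ws)$ is bounded by $|W_S|$, and its mean square over $\eta$ is $|W_S|$. Hence it is non-zero for some $\eta$ with trivial stabilizer. Then $\pm R_S^\eta$ is an irreducible cuspidal character \cite[\S\S7--8]{DL}.

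Let $f$ be its inflation, extended by zero and scaled to be idempotent. It is cuspidal by the Iwasawa decomposition. Let $\gamma$ lift $s$. By Lang's theorem, each stable conjugate of $\gamma$ in $G(\cO_k)$ reduces to a $G(\mathbb F_q)$-conjugate of $s$. So $\SO_\gamma(f)$ is a positive multiple of $f(\gamma)\neq0$.
\end{proof}

\section{Comparison of simple trace formulas}\label{TF_sec}

\subsection{The global situation}

Choose a finite Galois extension $L/F$ which contains $E$ and splits $G$, and let $\Gamma$ be its Galois group. By Krasner's lemma and passage to a decomposition field, $L/F$ is the completion at some place of a Galois extension $\bL/\bF$ of global fields with group $\Gamma$. Replace $\bF$ by a separable quartic extension which has no real place and in which this place splits completely, and replace $\bL$ by the compositum. We then have three distinct places
$$
v_0,\quad u,\quad u'
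$$
of $\bF$, at each of which $\bL/\bF$ has completion $L/F$ and decomposition group $\Gamma$. Let $\bE\subset\bL$ correspond to $E$. The action of $\Gamma$ on the based root datum defines a quasi-split $\bF$-group, again denoted $G$, with a Borel pair $(B,T_0)$. In this section and the next, $\wt H$ is formed using $\bE/\bF$. If a torus $Y$ splits over $\bL$, then so do $\wt Y$ and $Y^1$. We write $\A$ for the adeles of $\bF$.

Fix a central extension $1\to Z\to G'\to G\to1$ in which $Z$ is a power of ${\rm Res}_{\bL/\bF}\mathbb G_m$ and $G'_{\rm der}=\Gsc$ \cite[Prop.~3.1]{MS}. The torus $D=G'/\Gsc$ splits over $\bL$.

\subsection{Galois cohomology}

\begin{lemma}\label{TN}
Let $Y$ be an $\bF$-torus and $w$ a finite place.

{\rm (i)} Suppose that every character of $Y$ defined over $\bF_w$ is defined over $\bF$. Then the map $H^i(\bF,Y)\to\bigoplus_{v\ne w}H^i(\bF_v,Y)$ is surjective with finite kernel for $i=1$, and injective for $i=2$.

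{\rm (ii)} Suppose that $Y$ splits over $\bL$ and $w\in\{u,u'\}$. Then {\rm (i)} applies, and the map is bijective for $i=1$. Further, $Y(\bF)$ is dense in $\prod_{v\in S}Y(\bF_v)$ for every finite set $S$ not containing $w$.

{\rm (iii)} A class in $H^1(\bF,\wt G)$ or $H^1(\bF,G)$ which is trivial at all $v\ne u$ is trivial.
\end{lemma}

\begin{proof}
(i) Let $X=X^*(Y)$, and let $\vee$ denote ${\rm Hom}(-,\mathbb Q/\mathbb Z)$. Tate--Nakayama duality gives an exact sequence
\begin{multline*}
H^1(\bF,Y)\to\textstyle\bigoplus_vH^1(\bF_v,Y)\to H^1(\bF,X)^\vee\\
\to H^2(\bF,Y)\to\textstyle\bigoplus_vH^2(\bF_v,Y)\to H^0(\bF,X)^\vee .
\end{multline*}
The first map has finite kernel. We have $H^i(\bF_w,Y)=H^{2-i}(\bF_w,X)^\vee$, and the map $\iota_i$ from this group to $H^{2-i}(\bF,X)^\vee$ is dual to restriction. By hypothesis restriction is bijective on $H^0$. It is then injective on $H^1$, because $H^1(k,X)$ is the quotient of $H^0(k,X\otimes\mathbb Q/\mathbb Z)$ by the image of $H^0(k,X\otimes\mathbb Q)$. So $\iota_1$ is a surjection of finite groups and $\iota_2$ is injective. The assertions now follow from the exact sequence.

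(ii) The decomposition group at $w$ is $\Gamma$, so $\iota_1$ is bijective. The kernel of the first map above is dual to the kernel of $H^2(\Gamma,X)\to\prod_vH^2(\Gamma_v,X)$, which vanishes for the same reason. This proves bijectivity. For density, choose an exact sequence $1\to Y''\to Y'\to Y\to1$ of tori split by $\bL$, with $Y'$ induced. Let $y\in\prod_SY(\bF_v)$. By (i) its boundary in $\prod_SH^1(\bF_v,Y'')$ comes from $H^1(\bF,Y'')$, hence from some $y_0\in Y(\bF)$. Then $yy_0^{-1}$ lifts to $\prod_SY'(\bF_v)$, in which $Y'(\bF)$ is dense.

(iii) The boundary of the class in $H^2(\bF,\wt Z)$ vanishes by (i), so the class lifts to $H^1(\bF,\wt G')$. The lift is trivial at all $v\ne u$, since $H^1(\bF_v,\wt Z)=1$. By (ii) its image in $H^1(\bF,\wt D)$ is trivial. It therefore comes from $H^1(\bE,\Gsc)$. As $\bE$ has no real place, this set is trivial by the theorems of Kneser, Harder and Chernousov (\cite[Thm.~6.6]{PR}, \cite{Hd}). The argument for $G$ is the same.
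\end{proof}

For $k=\bF$ or $\bF_v$, put $C(k)=D(k)/N\wt D(k)$. The maps $G'(k)\to G(k)$ and $N:\wt Z(k)\to Z(k)$ are surjective, the second because $\bE\subset\bL$. So lifting to $G'(k)$ and projecting to $D(k)$ defines a homomorphism
$$
\nu:G(k)\to C(k).
$$
For $k=\bF_v$ we denote it by $\nu_v$. It is locally constant.

\begin{lemma}\label{nu}
{\rm (i)} The map $\nu$ is surjective with kernel $N\wt T_0(k)\cdot\Gsc(k)$. It is constant on strongly regular stable classes, and trivial on strongly regular norms.

{\rm (ii)} The map $C(\bF)\to\bigoplus_{v\ne u'}C(\bF_v)$ is bijective.
\end{lemma}

\begin{proof}
(i) Let $T_0'$ be the preimage of $T_0$ in $G'$. The kernels of $T_0'\to D$ and $T_0'\to T_0$ are induced tori. So both maps are surjective on points over $k$ and over $\bE\otimes k$, and the first assertion follows.

Let $\gamma$ be strongly regular, and let $T'\subset G'$ be the preimage of its centralizer. This is a torus. If $g^{-1}\gamma g$ is a stable conjugate and $\gamma'\in T'(k)$ lifts $\gamma$, then $g^{-1}\gamma'g$ is rational and has the same image in $D$ as $\gamma'$. Next suppose $N\delta=g^{-1}\gamma g$. Lift $\delta$ to $\delta'\in\wt G'(k)$ and $g$ to $g'\in\wt G'(k^s)$, and put $t'=g'\delta'\theta(g')^{-1}\in\wt T'(k^s)$. As in Lemma \ref{classes}, $t'\sigma(t')^{-1}$ lies in $(1-\theta)\wt T'$. So $Nt'$ is a rational lift of $\gamma$. Its image in $D$ is the norm of the image of $\delta'$.

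(ii) We have $C(k)=\ker[H^1(k,D^1)\to H^1(k,\wt D)]$. Apply Lemma \ref{TN}(ii) to $D^1$ and $\wt D$.
\end{proof}

\subsection{The geometric sides}

Fix a finite place $v_1\notin\{v_0,u,u'\}$ which splits completely in $\bL$ and to which Lemma \ref{cusp} applies. Let $\varpi$ be a uniformizer at $v_1$, and let $\wt A$ be the maximal $\bF$-split central torus of $\wt G$. Put
$$
\wt\Xi=\{\mu(\varpi)\mid\mu\in X_*(\wt A)\}\subset\wt G(\bF_{v_1}),\qquad\Xi=N\wt\Xi .
$$
The group $\Xi$ has finite index in $\wt\Xi^\theta$. The quotients $\wt G(\bF)\wt\Xi\backslash\wt G(\A)$ and $G(\bF)\Xi\backslash G(\A)$ have finite volume. Let $\wt R$ and $R$ be the representations on their cuspidal $L^2$-spaces. The automorphism $\theta$ acts on the first space.

We consider test functions $\boldsymbol\phi=\otimes\phi_v$ and $\boldsymbol f=\otimes f_v$, equal to the spherical unit elements at almost all places, such that:

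\smallskip

(T1) $f_{v_1}$ is the function of Lemma \ref{cusp}, and $\phi_{v_1}=f_{v_1}^{\otimes r}$. These are cuspidal and associated.

(T2) $\phi_u=\phi_\Omega$ and $f_u=f_\Omega$, for a set $\Omega$ as in Lemma \ref{bump} which lies in an elliptic maximal torus.

\smallskip

Let $\gamma\in G(\bF)$ satisfy $c(\gamma)\in c(\Omega)$. Its centralizer $T$ is elliptic at $u$. Since $u$ has decomposition group $\Gamma$, Lemma \ref{TN}(i) applies to $(T,u)$. Let $n(T)$ be the order of the finite kernel occurring there, and put
$$
J(\gamma)=n(T)\,{\rm vol}(T(\bF)\Xi\backslash T(\A))>0 .
$$
Here $T(\bF_u)$ carries the measure used in (T2), and $T(\cO_v)$ has volume $1$ for almost all $v$.

\begin{prop}\label{geom}
There is a constant $\kappa>0$ such that, under {\rm (T1)} and {\rm (T2)},
\begin{align}
\kappa\,\tr(\wt R(\boldsymbol\phi)\theta)&=\sum_{\gamma}\sum_{\zeta\in\Xi}J(\gamma)\prod_{v\ne u}\SO^\theta_{\gamma\zeta}(\phi_v),\label{g1}\\
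\tr R(\boldsymbol f)&=\sum_{\gamma}\sum_{\zeta\in\Xi}J(\gamma)\prod_{v\ne u}\SO_{\gamma\zeta}(f_v).\label{g2}
\end{align}
Here $\gamma$ runs over the stable classes in $G(\bF)$ with $c(\gamma)\in c(\Omega)$. Only finitely many terms are non-zero.
\end{prop}

\begin{proof}
For a non-zero term, $c(\gamma\zeta)$ lies in a fixed compact subset of $\fc(\A)$. The product formula, applied to the $\bF$-rational characters of $G$, leaves finitely many $\zeta$. The discreteness of $\fc(\bF)$ then leaves finitely many $\gamma$.

It is enough to treat (\ref{g1}). We use the simple trace formula of Deligne--Kazhdan in its twisted form (\cite[Ch.~1, \S2]{AC}, \cite[\S6]{Cl90}, \cite[\S5]{Ji}). By (T1), convolution by $\boldsymbol\phi$ maps the whole $L^2$-space into the cuspidal part, and the trace is the integral of the kernel over the diagonal. By (T2), only elements with strongly regular elliptic norm occur. So the trace is the sum, over the $\theta$-conjugacy classes of such elements $\delta\wt\zeta\in\wt G(\bF)\times\wt\Xi$, of
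$$
{\rm vol}(T(\bF)\wt\Xi^\theta\backslash T(\A))\ \TO_{\delta\wt\zeta\theta}(\boldsymbol\phi).
$$
Since $v_1$ splits, this term depends on $\wt\zeta$ only through $\zeta=N\wt\zeta$. The map $N:\wt\Xi/(1-\theta)\wt\Xi\to\Xi$ has finite kernel. We absorb its order and the index $[\wt\Xi^\theta:\Xi]$ into $\kappa$. After translating $\phi_{v_1}$ by $\wt\zeta$, it remains to show for fixed $\gamma$ that
\begin{equation}\label{count}
\sum_\delta\TO_{\delta\theta}(\boldsymbol\phi)=n(T)\prod_{v\ne u}\SO^\theta_\gamma(\phi_v),
\end{equation}
where $\delta$ runs over the $\theta$-conjugacy classes in $\wt G(\bF)$ with norm $\gamma$.

Both sides vanish unless $\gamma$ is a norm at every $v\ne u$, so assume this. Then $o(\gamma)=0$ by Lemma \ref{TN}(i), and we may fix $x^0\in\cP_\gamma(\bF)$. For almost all $v$, the fiber of $\wt c$ over $c(\gamma)$ is a homogeneous space of $\wt G$ over $\cO_v$, whose stabilizer is the torus $T$. By Lang's theorem its $\cO_v$-points form a single $\wt G(\cO_v)$-orbit. Also by Lang's theorem, $x^0_v$ is represented for almost all $v$ by a pair $(1,t)$ with $t\in\wt T(\cO_v)$. So for almost all $v$ only the class $x^0_v$ contributes to $\SO^\theta_\gamma(\phi_v)$, and it contributes $1$.

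The product in (\ref{count}) therefore expands as a sum over families $(x_v)_{v\ne u}$ of local $\theta$-conjugacy classes with norm $\gamma$, almost all equal to $x^0_v$. By Lemmas \ref{classes}(ii) and \ref{TN}(i), each family is the localization of exactly $n(T)$ elements of $\cP_\gamma(\bF)$. By Lemmas \ref{TN}(iii) and \ref{classes}(i), each of these elements is a $\theta$-conjugacy class in $\wt G(\bF)$. Its twisted orbital integral at $u$ is $1$ by (T2). This proves (\ref{count}).
\end{proof}

We now add a third condition. Its second alternative will serve to detect elements which are not norms.

\smallskip

(T3) $\phi_v$ and $f_v$ are associated for $v\notin\{v_0,u,u'\}$. At $u'$, either they are associated, or else $\phi_{u'}=0$ and $\nu_{u'}\neq1$ everywhere on the support of $f_{u'}$.

\begin{prop}\label{identity}
Assume {\rm (T1)--(T3)}. If $\phi_{v_0}$ and $f_{v_0}$ are associated, then $\kappa\,\tr(\wt R(\boldsymbol\phi)\theta)=\tr R(\boldsymbol f)$.
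\end{prop}

\begin{proof}
In the first alternative, (\ref{g1}) and (\ref{g2}) agree term by term. In the second, (\ref{g1}) is zero. Suppose that $(\gamma,\zeta)$ contributes to (\ref{g2}). Then $\gamma$ is a norm at every $v\ne u'$, so $\nu(\gamma)=1$ by Lemma \ref{nu}. But then $\SO_\gamma(f_{u'})=0$, which is a contradiction.
\end{proof}

\section{Local data}\label{data_sec}

\subsection{Statement}

Consider distributions
$$
\wt\Theta(\phi)=\sum_\Pi\wt m(\Pi)\tr(\Pi(\phi)I_\theta),\qquad\Theta(f)=\sum_\pi m(\pi)\tr\pi(f)
$$
on $G(E)$ and $G(F)$, with complex coefficients. A representation {\em occurs} if its coefficient is non-zero. We require that, for each compact open subgroup, only finitely many of the representations which occur have non-zero fixed vectors.

Let $S\ni v_0$ be a finite set of places containing the archimedean places and those ramified in $\bL$. Let $\cH^S$ be the restricted tensor product of the spherical Hecke algebras of the groups $\wt G(\bF_v)$. The product is over all $v\notin S$ in characteristic zero, and over the $v\notin S$ which split completely in $\bE$ in characteristic $p$. Let $b$ denote the base change homomorphism on $\cH^S$. Locally $h$ and $b(h)$ are associated, by Lemma \ref{push} at split places and by \cite{Cl90,Lab90} at the others.

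\begin{defn}
We call $(\wt\Theta,\Theta)$ a {\em Shintani pair} if $\wt\Theta(\phi)=\Theta(f)$ whenever $\phi$ and $f$ are associated. We call the pair {\em automorphic} if there are a set $S$ and a character $\mu$ of $\cH^S$ with the following property. Each $\Pi$ (resp.\ $\pi$) which occurs is the $v_0$-component of an irreducible constituent of $\wt R$ (resp.\ $R$), unramified outside $S$, on whose spherical vectors $h$ (resp.\ $b(h)$) acts by $\mu(h)$ for all $h\in\cH^S$.
\end{defn}

\begin{theorem}\label{density}
Two functions $\phi\in C_c^\infty(G(E))$ and $f\in C_c^\infty(G(F))$ are associated if and only if $\wt\Theta(\phi)=\Theta(f)$ for every automorphic Shintani pair.
\end{theorem}

One implication holds by definition. The rest of this section proves the other.

\subsection{The spectral sides}

\begin{lemma}\label{spectral}
Suppose that $\wt\Theta(\phi)=\Theta(f)$ for every automorphic Shintani pair. Then $\kappa\,\tr(\wt R(\boldsymbol\phi)\theta)=\tr R(\boldsymbol f)$ for all test functions which satisfy {\rm (T1)--(T3)} and have $\phi_{v_0}=\phi$, $f_{v_0}=f$.
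\end{lemma}

\begin{proof}
Fix the components at the finite places $v\ne v_0$. Take $S\supset\{v_0,v_1,u,u'\}$ so large that these components are the unit elements outside $S$. Let $G_\infty$ be the product of the groups $G(\bF_v)$ over the archimedean places; it is trivial in characteristic $p$. These places are complex, so the corresponding group for $\wt G$ is $G_\infty^r$.

For an irreducible unitary representation $\tau$ of $G_\infty$, let $V(\tau)$ and $\wt V(\tau)$ be the smooth parts of the multiplicity spaces of $\tau$ in $R$ and of $\tau^{\boxtimes r}$ in $\wt R$. They are admissible semisimple representations of the finite adelic groups, by the finiteness theorems of Harish-Chandra and Harder. Only the $\theta$-stable representations $\tau^{\boxtimes r}$ of $G_\infty^r$ contribute to the twisted trace. We let $\theta$ act on them by cyclic permutation, which determines its action on $\wt V(\tau)$. If $f_\infty$ is the push-forward of $\phi_\infty$ under multiplication, then the twisted trace of $\phi_\infty$ on $\tau^{\boxtimes r}$ is $\tr\tau(f_\infty)$. By Proposition \ref{geom} we may assume that $f_\infty$ is this push-forward. For any functions at $v_0$ we then have an absolutely convergent expansion
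\begin{equation}\label{expand}
\kappa\,\tr(\wt R(\boldsymbol\phi)\theta)-\tr R(\boldsymbol f)=\sum_\tau d(\tau)\tr\tau(f_\infty),
\end{equation}
where $d(\tau)=\kappa\tr(\boldsymbol\phi_{\rm fin}\theta\,|\,\wt V(\tau))-\tr(\boldsymbol f_{\rm fin}\,|\,V(\tau))$.

Decompose the vectors of $\wt V(\tau)$ and $V(\tau)$ which are spherical outside $S$ into eigenspaces for $\cH^S$, which acts on the second space through $b$. Taking the traces of the diagonal blocks gives a finite sum
\begin{equation}\label{dtau}
d(\tau)=\sum_\mu\big(\wt\Theta_{\tau,\mu}(\phi_{v_0})-\Theta_{\tau,\mu}(f_{v_0})\big).
\end{equation}
The distributions here have the required form. Indeed, at a fixed level away from $v_0$, the eigenspaces are admissible semisimple representations of $G(E)$ and $G(F)$. In the twisted trace, the isotypic component of $\Pi$ contributes a multiple of $\tr(\Pi(\phi_{v_0})I_\theta)$ if $\Pi$ is $\theta$-stable, and nothing otherwise.

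Suppose for a moment that $\phi_{v_0}$ and $f_{v_0}$ are associated. By Proposition \ref{identity}, (\ref{expand}) vanishes for every $f_\infty$. By the linear independence of unitary characters for absolutely convergent sums \cite[Lemma 6.1]{LL}, every $d(\tau)$ vanishes. This remains true if we replace the unit elements by $h\in\cH^S$ and $b(h)$, which multiplies the $\mu$-term of (\ref{dtau}) by $\mu(h)$. So each term vanishes separately. Thus each $(\wt\Theta_{\tau,\mu},\Theta_{\tau,\mu})$ is an automorphic Shintani pair.

Finally take $\phi_{v_0}=\phi$ and $f_{v_0}=f$. By hypothesis (\ref{dtau}) vanishes, and hence so does (\ref{expand}).
\end{proof}

\subsection{Approximation}

\begin{lemma}\label{approx}
For $v\in\{v_0,u,v_1\}$, let $U_v\subset G(\bF_v)$ be a non-empty open set of strongly regular elements. Assume that $U_u$ consists of norms. Then there is $\gamma\in G(\bF)$ which lies in these three sets, is a norm at every $v\notin\{v_0,u'\}$, and either is a norm at $u'$ or has $\nu_{u'}(\gamma)\ne1$.
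\end{lemma}

\begin{proof}
By Lemma \ref{nu} there is $\gamma_1\in G(\bF)$ with $\nu_{v_0}(\gamma_1)\in\nu_{v_0}(U_{v_0})$, and with $\nu_v(\gamma_1)=1$ for $v\notin\{v_0,u'\}$. Each of the three sets $U_v$ then meets $\gamma_1N\wt T_0(\bF_v)\Gsc(\bF_v)$. Apply Lemma \ref{TN}(ii) to $\wt T_0$, with $w=u'$. After multiplying $\gamma_1$ by an element of $N\wt T_0(\bF)$, we may assume that each $U_v$ meets $\gamma_1\Gsc(\bF_v)$.

Let $v$ be any other place with $\nu_v(\gamma_1)=1$. The coset $\gamma_1\Gsc(\bF_v)$ contains $Ns$ for some $s\in\wt T_0(\bF_v)$. It therefore contains $N(ss')$ for all $s'\in\wt T_{0,\rm sc}(\bF_v)$, where $T_{0,\rm sc}$ is the preimage of $T_0$ in $\Gsc$. These elements are Zariski dense in a coset of $T_0\cap G_{\rm der}$, and the Weyl group acts faithfully on this torus. So $\gamma_1\Gsc(\bF_v)$ meets the open set of strongly regular norms. We call this set $U_v$.

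Choose a further finite place $v_2\notin\{v_0,v_1,u,u'\}$ which splits completely in $\bL$. Let $S$ be a finite set of finite places, not containing $v_2$. Assume that it contains $v_0,v_1,u,u'$, the ramified places, and the places other than $v_2$ where $\gamma_1$ is not integral. By strong approximation for $\Gsc$ away from $v_2$ (\cite[Thm.~7.12]{PR}, \cite{Pr}), there is $\gamma\in\gamma_1\Gsc(\bF)$ which lies in $U_v$ for each $v\in S$ where this set is defined, and which is integral at the finite places outside $S\cup\{v_2\}$. At the latter places the stable orbital integral of the unit element at $\gamma$ is positive, so $\gamma$ is a norm by Theorem \ref{unit}. At $v_2$ and at the archimedean places every element is a norm.
\end{proof}

\subsection{End of the proof of Theorem \ref{density}}

Let $\phi,f$ satisfy the hypothesis of Lemma \ref{spectral}, and suppose that they are not associated. By local constancy, $\SO^\theta_\gamma(\phi)\ne\SO_\gamma(f)$ on a non-empty open set $U_{v_0}$ of strongly regular elements. Let $U_{v_1}\subset G(\cO_{v_1})$ be a non-empty open set of strongly regular elements on which $\SO_\gamma(f_{v_1})\ne0$. Let $U_u$ be the set of strongly regular elliptic norms. It is non-empty, because $G$ has an elliptic maximal torus $T$ over $\bF_u$ \cite[\S10.5]{KP}, and $N\wt T(\bF_u)$ is open in $T(\bF_u)$. Take $\gamma$ as in Lemma \ref{approx}.

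We choose the test functions as follows. At $v_0$ take $\phi$ and $f$. At $v_1$ use (T1), and at $u$ use (T2) with $\Omega$ a neighborhood of $\gamma$. If $\nu_{u'}(\gamma)\ne1$, let $\phi_{u'}=0$, and let $f_{u'}$ be the characteristic function of a small neighborhood of $\gamma$. At all remaining places $\gamma$ is a norm, and we choose associated functions with $\SO_\gamma(f_v)\ne0$. The unit elements serve at almost all places, Lemma \ref{bump} serves at the other finite places, and the archimedean places are split. Thus (T1)--(T3) hold, and by Lemma \ref{spectral} the sums (\ref{g1}) and (\ref{g2}) are equal.

These sums are finite, and distinct stable classes have distinct images in $\fc(\bF_u)$. After shrinking $\Omega$, only the class of $\gamma$ remains. Since $\gamma$ and the support of $f_{v_1}$ lie in $G(\cO_{v_1})$, only $\zeta=1$ contributes. If $\gamma$ is a norm at $u'$, we cancel the common non-zero factors and obtain $\SO^\theta_\gamma(\phi)=\SO_\gamma(f)$. If $\nu_{u'}(\gamma)\ne1$, we obtain $\SO_\gamma(f)=0$. In that case $\nu_{v_0}(\gamma)\ne1$ by Lemma \ref{nu}(ii), so $\gamma$ is not a norm at $v_0$, and $\SO^\theta_\gamma(\phi)=0$ as well. Both conclusions contradict $\gamma\in U_{v_0}$. \qed

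\section{Base change in arbitrary blocks}\label{main_sec}

\subsection{The parameters in an automorphic pair}

\begin{prop}\label{rigid}
Assume {\rm (a)} or {\rm (b)}, and let $(\wt\Theta,\Theta)$ be an automorphic Shintani pair. Then the parameters $\lambda_\Pi$ and $\lambda_\pi|_{W_E}$, for all $\Pi$ and $\pi$ which occur, lie in a single $\approx$-class.
\end{prop}

\begin{proof}[Proof in case {\rm (a)}]
We use the following theorem. A cuspidal representation of a reductive group over a global function field, with central character of finite order, has a continuous $\ell$-adic Galois parameter. This parameter matches the Satake parameters at almost all places \cite[Thm.~12.3]{Laf}. Its restriction to the Weil group at any place has as semisimplification the parameter of the local component (\cite{GL}, \cite[Thms.~A and C]{LH}).

Apply this to the cuspidal representations which globalize the given $\Pi$ and $\pi$. In the case of $\pi$, restrict the parameter to $\Gal(\bE^s/\bE)$. Let $\sigma_1,\sigma_2$ be any two of the resulting homomorphisms from $\Gal(\bE^s/\bE)$ to ${}^LG_{\bE}=\widehat G\rtimes\Gal(\bL/\bE)$. Compose them with the map to the affine quotient ${}^LG_{\bE}/\!/\widehat G$. The character $\mu$ determines the values of these two continuous maps at all Frobenius elements of almost all places of $\bE$ which are split over $\bF$. These places have Dirichlet density one. By Chebotarev's theorem the two maps agree everywhere. Restrict to $W_E$. Semisimplification does not change images in ${}^LG_{\bE}/\!/\widehat G$, and semisimple elements with the same image are $\widehat G$-conjugate. This proves the assertion.
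\end{proof}

\begin{proof}[Proof in case {\rm (b)}]
The global group $G$ is classical of the same type. Let $\bK\subset\bL$ be the quadratic extension defining it if it is unitary, and let $\bK=\bF$ otherwise. Let ${\rm std}$ be the standard representation of $\widehat G$, of dimension $n$.

We use the following theorem. For a cuspidal representation $\boldsymbol\pi$ of $G(\A)$ there is an isobaric automorphic representation of ${\rm GL}_n(\A_\bK)$ whose semisimple parameter above each finite place $v$ is ${\rm std}\circ\lambda_{\boldsymbol\pi_v}$. This has two ingredients. By \cite[Thm.~1.5.2]{Ar} and \cite[Thm.~2.5.2]{Mok}, there is a global parameter $\psi$ such that each $\boldsymbol\pi_v$ belongs to the packet of $\psi_v$. By M\oe glin's results on the extended cuspidal support (\cite[\S4]{Moe09}, \cite{Moe14}), $\lambda_\pi$ is compatible with parabolic induction, and all members of that packet have the semisimple parameter $w\mapsto\psi_v(w,d_w,d_w)$, where $d_w={\rm diag}(|w|^{1/2},|w|^{-1/2})$.

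Apply this theorem over $\bE$ to a globalization of $\Pi$. We obtain an isobaric representation of ${\rm GL}_n(\A_{\bK\bE})$. (If $G$ is unitary and $\bK\subset\bE$, then $G_\bE={\rm GL}_n$, and we take the globalization itself.) Next apply it over $\bF$ to a globalization of $\pi$, and base change from $\bK$ to $\bK\bE$ in steps of prime degree. This base change exists and is local base change at every place \cite[Ch.~3, Thms.~4.2 and 5.1]{AC}, so it restricts the local parameters \cite[Lemma VII.2.6]{HT}.

The Satake parameters outside $S$ of all the isobaric representations so obtained are determined by $\mu$. By strong multiplicity one \cite[Thm.~4.4]{JS} these representations coincide. Looking above $v_0$, we see that the parameters in question become isomorphic after composition with ${\rm std}$. By \cite[Thm.~8.1]{GGP} they lie in one $\approx$-class.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

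Let $(\wt\Theta,\Theta)$ be an automorphic Shintani pair. By Proposition \ref{rigid} there is a scalar $\beta_0$ such that $z(\Pi)=\beta_0$ and $z'(\pi)=\beta_0$ for all $\Pi$ and $\pi$ which occur. If $\phi$ and $f$ are associated, then
$$
\wt\Theta(z*\phi)=\beta_0\,\wt\Theta(\phi)=\beta_0\,\Theta(f)=\Theta(z'*f).
$$
By Theorem \ref{density}, $z*\phi$ and $z'*f$ are associated. Corollary \ref{levels} now follows from Theorem \ref{unit}. \qed

\section{Elementary functions and the principal series}\label{ps_sec}

\subsection{Definition and traces}

In this section $F$, $E$ and $G$ are arbitrary. Let $T_0(F)^+$ be the set of $t\in T_0(F)$ with $|\alpha(t)|<1$ for all absolute roots $\alpha$ in $U$. Its elements are strongly regular. Let $T_0(E)^+$ be its preimage under $N$. The modulus characters satisfy $\delta_{B(E)}=\delta_{B(F)}\circ N$.

The twisted character of $\Pi$ is a locally constant function on the set of elements with strongly regular norm. Its value at $t\in T_0(E)^+$ is
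$$
\delta_{B(E)}^{1/2}(t)\,\tr\big((r_B\Pi)(t)I_\theta\big).
$$
This is Casselman's theorem \cite{Cas}. The twisted version is in \cite{Rog}, and in \cite{Lem} for arbitrary characteristic.

Fix $\eta\in C_c^\infty(G(E))$ with integral $1$. The map $(x,t)\mapsto x^{-1}t\theta(x)$ from $G(E)\times T_0(E)^+$ to $G(E)$ is a submersion. For $h\in C_c^\infty(T_0(E)^+)$, define the {\em elementary function} $\cE(h)\in C_c^\infty(G(E))$ to be the push-forward of $\eta\otimes\delta_{B(E)}^{-1/2}h$ under this map. Casselman's theorem gives
\begin{equation}\label{eltrace}
\tr\big(\Pi(\cE(h))I_\theta\big)=\tr\big((r_B\Pi)(h)I_\theta\big).
\end{equation}
We use the same construction over $F$. Let $N_*h$ be the push-forward of $h$ under the submersion $N:T_0(E)\to T_0(F)$. Both $\wt c_*\cE(h)$ and $c_*\cE(N_*h)$ are equal to $c_*(\delta_{B(F)}^{-1/2}N_*h)$. So $\cE(h)$ and $\cE(N_*h)$ are associated, by Lemma \ref{push}.

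\begin{prop}\label{jacquet}
For every Shintani pair and every $h\in C_c^\infty(T_0(E))$,
$$
\sum_\Pi\wt m(\Pi)\tr\big((r_B\Pi)(h)I_\theta\big)=\sum_\pi m(\pi)\tr\,(r_B\pi)(N_*h).
$$
\end{prop}

\begin{proof}
Fix $y\in T_0(F)^+$. For $n\in\mathbb Z$ put $h_n(t)=h(y^{-n}t)$, and let $d(n)$ be the difference of the two sides for $h_n$. The function $N_*h_n$ is the translate of $N_*h$ by $y^{rn}$. By Jacquet's lemma, the representations which contribute to some $d(n)$ have non-zero vectors fixed by a compact open subgroup independent of $n$. So they are finite in number. Their Jacquet modules are finite-dimensional. Hence $d(n)=\tr(P^nQ)$ for two operators $P,Q$ on a finite-dimensional space, with $P$ invertible.

For large $n$ the function $h_n$ is supported in $T_0(E)^+$. Then $d(n)=0$, by (\ref{eltrace}) and the association of the elementary functions. Since $P$ is invertible, the Cayley--Hamilton theorem gives $d(n)=0$ for all $n$. Take $n=0$.
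\end{proof}

We record how the traces on Jacquet modules are computed. The socle filtration of $r_B\Pi$ under $T_0(E)$ is stable under $I_\theta$. On its graded pieces $T_0(E)$ acts by characters $\xi$, each of which lies in the supercuspidal support of $\Pi$. Suppose that $h$ satisfies, for some scalar $s$ and for all these $\xi$,
$$
\xi(h)=s\ \text{ if $\xi$ extends $\wt\chi$},\qquad\xi(h)=0\ \text{ otherwise}.
$$
Computing on the graded pieces, we find
\begin{equation}\label{graded}
\tr\big((r_B\Pi)(h)I_\theta\big)=s\,\tr\big(I_\theta\,|\,(r_B\Pi)^{\wt\chi}\big).
\end{equation}

\subsection{Existence of units}

Fix $y\in T_0(F)^+$, and let $W(E)$ be the relative Weyl group over $E$. For a character $\xi$ of $T_0(E)$, write
$$
\prod_{w\in W(E)}\big(1-\xi(wy)^{-1}X\big)=1-\sum_{n=1}^{|W(E)|}z_n(\xi)X^n .
$$
The $z_n$ are $W(E)$-invariant regular functions. So they define elements of $\fZ(G(E))$ supported on the principal series blocks. Let $\varepsilon\in C_c^\infty(T_0(E)_c)$ be the idempotent attached to $\wt\chi$, and put $\varepsilon_n(t)=\varepsilon(y^{-n}t)$. For $n\geq1$ this is supported in $T_0(E)^+$.

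\begin{lemma}\label{units}
The function $\sum_nz_n*\cE(\varepsilon_n)$ is a twisted $\wt\chi$-unit. For $r=1$ the same formula gives a $\chi$-unit.
\end{lemma}

\begin{proof}
By (\ref{eltrace}), its twisted trace on $\Pi$ is $\tr((r_B\Pi)(h)I_\theta)$, where $h=\sum_nz_n(\Pi)\varepsilon_n$. Putting $X=\xi(y)$ above gives $\sum_nz_n(\xi)\xi(y)^n=1$. So (\ref{graded}) applies with $s=1$.
\end{proof}

\subsection{Proof of Theorem \ref{ps}}

The function $\xi\mapsto z(\xi)$ is regular on the variety of extensions of $\wt\chi$. Hence there is $h\in C_c^\infty(T_0(E))$ with $\xi(h)=z(\xi)$ if $\xi$ extends $\wt\chi$, and $\xi(h)=0$ otherwise. By (\ref{graded}) and the definition of a twisted unit,
$$
\tr\big((r_B\Pi)(h)I_\theta\big)=z(\Pi)\tr\big(I_\theta\,|\,(r_B\Pi)^{\wt\chi}\big)=\tr\big(\Pi(z*\wt e)I_\theta\big).
$$
For a character $\xi$ of $T_0(F)$ we have $\xi(N_*h)=(\xi\circ N)(h)$. This equals $b(z)(\xi)$ if $\xi$ extends some $\chi$ with $\chi\circ N=\wt\chi$, and it is zero otherwise. Therefore
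$$
\tr\,(r_B\pi)(N_*h)=\sum_{\chi\circ N=\wt\chi}b(z)(\pi)\,\dim\,(r_B\pi)^\chi=\tr\pi\Big(\sum_{\chi\circ N=\wt\chi}b(z)*e_\chi\Big).
$$
Proposition \ref{jacquet} now says that $\wt\Theta(z*\wt e)=\Theta(\sum_\chi b(z)*e_\chi)$ for every Shintani pair. By Theorem \ref{density} the two functions are associated. \qed

\begin{thebibliography}{AGIKMS}
\small

\bibitem[Ar]{Ar} J.~Arthur, {\em The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.

\bibitem[AC]{AC} J.~Arthur, L.~Clozel, {\em Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, 1989.

\bibitem[AGIKMS]{AGIKMS} H.~Atobe, W.~T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'inguez, S.~W.~Shin, {\em Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.

\bibitem[BI]{BI} S.~Bartling, K.~Ito, {\em Close fields, affine Springer fibers and fundamental lemmas}, arXiv:2603.18574.

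\bibitem[Cas]{Cas} W.~Casselman, {\em Characters and Jacquet modules}, Math. Ann. 230 (1977).

\bibitem[CH]{CH} J.~Chi, T.~Haines, {\em On the cohomology of simple Shimura varieties with non quasi-split local groups}, arXiv:2501.12127.

\bibitem[Cl90]{Cl90} L.~Clozel, {\em The fundamental lemma for stable base change}, Duke Math. J. 61 (1990).

\bibitem[CF]{CF} S.~Cotner, T.~Feng, {\em Local Langlands functoriality for Yu's supercuspidals II}, arXiv:2609.16387.

\bibitem[DL]{DL} P.~Deligne, G.~Lusztig, {\em Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).

\bibitem[FS]{FS} L.~Fargues, P.~Scholze, {\em Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[GGP]{GGP} W.~T.~Gan, B.~Gross, D.~Prasad, {\em Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012).

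\bibitem[GL]{GL} A.~Genestier, V.~Lafforgue, {\em Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.

\bibitem[H09]{H09} T.~Haines, {\em The base change fundamental lemma for central elements in parahoric Hecke algebras}, Duke Math. J. 149 (2009).

\bibitem[H12]{H12} T.~Haines, {\em Base change for Bernstein centers of depth zero principal series blocks}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012); arXiv:1012.4968.

\bibitem[H14]{H14} T.~Haines, {\em The stable Bernstein center and test functions for Shimura varieties}, in: Automorphic forms and Galois representations, vol.~2, Cambridge, 2014; arXiv:1304.6293.

\bibitem[Hal]{Hal} T.~Hales, {\em On the fundamental lemma for standard endoscopy: reduction to unit elements}, Canad. J. Math. 47 (1995).

\bibitem[HD]{HD} C.~Halleck-Dub\'e, {\em The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

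\bibitem[HK]{HK} P.~Hamacher, W.~Kim, {\em On $G$-isoshtukas over function fields}, Selecta Math. 27 (2021).

\bibitem[Han]{Han} D.~Hansen, {\em Excursion operators and the stable Bernstein center}, preprint, 2026.

\bibitem[Hd]{Hd} G.~Harder, {\em \"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III}, J. Reine Angew. Math. 274/275 (1975).

\bibitem[Har]{Har} M.~Harris, {\em Local Langlands correspondences}, arXiv:2205.03848.

\bibitem[HT]{HT} M.~Harris, R.~Taylor, {\em The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. 151, 2001.

\bibitem[JS]{JS} H.~Jacquet, J.~Shalika, {\em On Euler products and the classification of automorphic forms II}, Amer. J. Math. 103 (1981).

\bibitem[Ji]{Ji} W.~Jiang, {\em Base change fundamental lemma for central elements in depth-zero Hecke algebras over local function fields}, arXiv:2607.10073.

\bibitem[KP]{KP} T.~Kaletha, G.~Prasad, {\em Bruhat--Tits theory: a new approach}, Cambridge, 2023.

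\bibitem[Ko82]{Ko82} R.~Kottwitz, {\em Rational conjugacy classes in reductive groups}, Duke Math. J. 49 (1982).

\bibitem[Ko86a]{Ko86a} R.~Kottwitz, {\em Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986).

\bibitem[Ko86b]{Ko86b} R.~Kottwitz, {\em Base change for unit elements of Hecke algebras}, Compositio Math. 60 (1986).

\bibitem[Lab90]{Lab90} J.-P.~Labesse, {\em Fonctions \'el\'ementaires et lemme fondamental pour le changement de base stable}, Duke Math. J. 61 (1990).

\bibitem[Lab99]{Lab99} J.-P.~Labesse, {\em Cohomologie, stabilisation et changement de base}, Ast\'erisque 257 (1999).

\bibitem[LL]{LL} J.-P.~Labesse, R.~Langlands, {\em $L$-indistinguishability for ${\rm SL}(2)$}, Canad. J. Math. 31 (1979).

\bibitem[Laf]{Laf} V.~Lafforgue, {\em Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).

\bibitem[Lem]{Lem} B.~Lemaire, {\em Caract\`eres tordus des repr\'esentations admissibles}, in: Ast\'erisque 386 (2017).

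\bibitem[Li]{Li} S.~Li, {\em Base change fundamental lemma for Bernstein centers of principal series blocks}, arXiv:2602.12336.

\bibitem[LH]{LH} S.~D.~Li-Huerta, {\em Local-global compatibility over function fields}, arXiv:2301.09711.

\bibitem[MS]{MS} J.~Milne, K.-y.~Shih, {\em Conjugates of Shimura varieties}, in: Lecture Notes in Math. 900, 1982.

\bibitem[Moe09]{Moe09} C.~M\oe glin, {\em Comparaison des param\`etres de Langlands et des exposants \`a l'int\'erieur d'un paquet de Langlands}, J. Lie Theory 19 (2009).

\bibitem[Moe14]{Moe14} C.~M\oe glin, {\em Paquets stables des s\'eries discr\`etes accessibles par endoscopie tordue; leur param\`etre de Langlands}, Contemp. Math. 614 (2014).

\bibitem[Mok]{Mok} C.~P.~Mok, {\em Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

\bibitem[PR]{PR} V.~Platonov, A.~Rapinchuk, {\em Algebraic groups and number theory}, Academic Press, 1994.

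\bibitem[Pr]{Pr} G.~Prasad, {\em Strong approximation for semi-simple groups over function fields}, Ann. of Math. 105 (1977).

\bibitem[Rog]{Rog} J.~Rogawski, {\em Trace Paley--Wiener theorem in the twisted case}, Trans. Amer. Math. Soc. 309 (1988).

\bibitem[Sch]{Sch} P.~Scholze, {\em The local Langlands correspondence for ${\rm GL}_n$ over $p$-adic fields}, Invent. Math. 192 (2013).

\bibitem[Var]{Var} S.~Varma, {\em Some comments on the stable Bernstein center}, preprint, 2024.

\end{thebibliography}

\end{document}
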